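\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sA}{\mathcal{A}}
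\newcommand{\fS}{\mathfrak{S}}
\newcommand{\LG}{\mathrm{LG}}

\begin{document}
\title{Prym curves of genus five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \'etale double cover of a curve of genus $g$ is given by a point of order two in its Jacobian. The moduli space $\sR_g$ of such covers is known to be rational for $g\leq 4$ and unirational for $g\leq 7$. We prove that $\sR_5$ and $\sR_6$ are rational, even over $\Q$. In genus five, we realize a general Prym curve as a family of lines on a quadric threefold. In genus six, we use Lagrangian degeneracy loci on the quintic del Pezzo surface to encode a general Prym curve by fifteen points on five projective lines.
\end{abstract}

\section{Introduction}

A smooth projective curve $C$ of genus $g$, together with a nontrivial line bundle $\tau$ such that $\tau^{2}\cong\sO_C$, is called a \emph{Prym curve}. It determines an \'etale double cover of $C$ and hence a principally polarized abelian variety of dimension $g-1$. The resulting Prym map $\sR_g\to\sA_{g-1}$ is dominant for $g\leq 6$, and it has degree $27$ for $g=6$, see \cite{DS}. This gives the moduli spaces $\sR_5$ and $\sR_6$ a special role: they provide a description in terms of curves of the general abelian fourfold and fivefold, which are not Jacobians.

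The birational geometry of $\sR_g$ has been studied since the early 1980s, see \cite{VerSurvey} for a survey. The space is rational for $g\leq 4$ \cite{Cat,DolR} and of general type for large $g$ \cite{FL}. Donagi \cite{Don} and Verra \cite{VerA5} proved in 1984 that $\sR_6$ is unirational. The same was shown for $\sR_5$ by Izadi, Lo Giudice and Sankaran \cite{ILS}, see also \cite[Section~4.6]{VerSurvey}, and for $\sR_7$ by Farkas and Verra \cite{FV7}. Loughran and Sankaran \cite{LS} obtained unirational parametrizations of $\sR_5$ and $\sR_6$ over $\Q$. The underlying moduli spaces of curves $\sM_5$ and $\sM_6$ are rational by theorems of Katsylo \cite{Kat} and Shepherd-Barron \cite{SB}. For $\sR_5$ and $\sR_6$, to our knowledge, the question of rationality has remained open.

We answer this question: \emph{both $\sR_5$ and $\sR_6$ are rational varieties, and they are rational over $\Q$.} In each case, we write down a family of Prym curves from which the parameters can be read off again. In genus five, we start with a smooth quadric in $\P^4$ and a diagonal matrix $\Delta$, and we consider the points $x\in\P^4$ such that the line through $x$ and $\Delta x$ lies on the quadric. This identifies $\sR_5$ birationally with a $\P^{10}$-bundle over the moduli space of binary quintics. In genus six, the curves have equations of the form
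\[ \det\bigl(B+\diag(t_1,\dots,t_5)\bigr)=0, \]
where $B$ is a constant symmetric matrix and $t_1,\dots,t_5$ are the five conic bundles on the quintic del Pezzo surface. This identifies $\sR_6$ birationally with a quotient $(\P^1)^{15}/\fS_5$.

The closest earlier work is in genus six. We rely on Shepherd-Barron's description of $\sM_6$ by means of the quintic del Pezzo surface, and like him we end with a linear representation of $\fS_5$. Farkas and Verra \cite{FVA5} dominate $\sR_6$ by a $15$-dimensional linear system of conic bundles over the same surface; see also \cite{CR} for recent work on the Chow ring of $\sR_6$. Verra \cite{VerIgusa} proved the rationality of a related cover of $\sA_5$, of degree $36$. What we need in addition is a parametrization whose fibers are the orbits of a group with a computable quotient.

Here is the plan of the paper. Section~\ref{sec:setup} fixes the notation and reduces the problem to two statements about a parameter space, see Lemma~\ref{lemma:twostatements}. Section~\ref{sec:five} verifies both of them in genus five. In Section~\ref{sec:six}, we attach a Prym curve of genus six to a general point of a Lagrangian Grassmannian and determine when two such curves are isomorphic. Section~\ref{sec:fifteen} computes the resulting quotient with the help of one explicit Lagrangian subspace.

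\section{Parameter spaces for Prym curves}\label{sec:setup}

We work over $\C$ until the last proof of the paper. Projective spaces and projective bundles parametrize one-dimensional subspaces. Two Prym curves $(C,\tau)$ and $(C',\tau')$ are isomorphic if there is an isomorphism $\varphi\colon C\to C'$ with $\varphi^*\tau'\cong\tau$. The coarse moduli space $\sR_g$ is an irreducible variety of dimension $3g-3$, see \cite{FL}. By Riemann--Roch, a line bundle $\tau$ of degree zero on $C$ satisfies
\begin{equation}\label{eq:rr}
h^0(C,K_C\otimes\tau)=\begin{cases} g & \text{if $\tau$ is trivial},\\ g-1&\text{otherwise.}\end{cases}
\end{equation}

If a linear algebraic group $G$ acts on an irreducible variety $X$, we write $X/G$ for any variety with function field $\C(X)^G$. By Rosenlicht's theorem \cite{Ros}, it can be chosen as the geometric quotient of a dense $G$-stable open subset of $X$. The action is \emph{generically free} if a general point has trivial stabilizer. We will use the following standard result, known as the no-name lemma, see \cite{BK,DolInv}.

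\begin{lemma}\label{lemma:noname}
Let $G$ act generically freely on $X$ and let $\sE$ be a $G$-linearized vector bundle of rank $r$ on $X$. Then $\sE/G$ is birational to $X/G\times\A^r$ and $\P(\sE)/G$ is birational to $X/G\times\P^{r-1}$. This holds over every field of characteristic zero.
\end{lemma}

Indeed, after shrinking $X$, the quotient map is a $G$-torsor, so that $\sE$ descends to a vector bundle on $X/G$. Our proof has the same two steps in both genera.

\begin{lemma}\label{lemma:twostatements}
Let a linear algebraic group $G$ act on an irreducible variety $X$. Suppose that:
\begin{enumerate}
\item[$(*)$] There are a dense $G$-stable open subset $U\subseteq X$ and a morphism $m\colon U\to\sR_g$ whose nonempty fibers are exactly the $G$-orbits.
\item[$(**)$] The quotient $X/G$ is rational of dimension $3g-3$.
\end{enumerate}
Then $m$ induces a birational map $X/G\dashrightarrow\sR_g$, and $\sR_g$ is rational.
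\end{lemma}
\begin{proof}
After shrinking $U$, the geometric quotient $U/G$ exists, and by $(*)$ the map $m$ induces an injective morphism $U/G\to\sR_g$. Source and target are irreducible of the same dimension, so this morphism is dominant. An injective dominant morphism of complex varieties is birational.
\end{proof}

\begin{remark}
To define $m$, it is enough to give a family of Prym curves \'etale locally on $U$, in such a way that the isomorphism class of a fiber depends only on the point of $U$. The local morphisms to $\sR_g$ then agree on overlaps and descend to $U$.
\end{remark}

\section{Genus five and lines on a quadric threefold}\label{sec:five}

Recall that the lines on a smooth quadric $Q\subset\P^4$ form a variety $F(Q)\cong\P^3$, and that its Pl\"ucker embedding in $\P^9$ is given by the complete linear system $|\sO_{\P^3}(2)|$. This expresses the isomorphism $\bigwedge^2\C^5\cong\Sym^2\C^4$ of representations of $\mathrm{Spin}_5=\mathrm{Sp}_4$. The same Veronese threefold appears in the description of Nikulin surfaces of genus six in \cite{FVtheta}. For us, it supplies the square root that defines $\tau$.

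\subsection{The construction}

Let $P$ be a vector space of dimension two. Take pairwise linearly independent vectors $\ell=(\ell_1,\dots,\ell_5)$ in $P$, viewed as linear forms on $P^*$, and a symmetric $5\times5$ matrix $B=(b_{ij})$. We define
\begin{equation}\label{eq:curvefive}
C=\Bigl\{x\in\P^4 \Bigm| \sum_{i,j} b_{ij}\,x_ix_j\,\ell_i\ell_j=0 \text{ in } \Sym^2P\Bigr\}.
\end{equation}
This is an intersection of three quadrics. We call $(\ell,B)$ \emph{admissible} if $B$ is invertible, all $b_{ii}$ are nonzero, and the three quadrics meet transversally. In this case, $C$ is a smooth connected curve of genus five, canonically embedded in $\P^4$.

If $x$ is not one of the five coordinate points, then the vectors
\[ \bigl(\ell_1(u)x_1,\dots,\ell_5(u)x_5\bigr),\qquad u\in P^*, \]
form a subspace $W_x\subset\C^5$ of dimension two. The equation in \eqref{eq:curvefive} says that the quadratic form $B$ vanishes on $W_x$.

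\begin{lemma}\label{lemma:smoothfive}
For any $\ell$ and for general $B$, the pair $(\ell,B)$ is admissible.
\end{lemma}
\begin{proof}
If all $b_{ii}$ are nonzero, then $C$ contains no coordinate point. For any other point $x$, the restriction of quadratic forms from $\C^5$ to $W_x$ is surjective. Thus, as $B$ varies, the equations \eqref{eq:curvefive} generate the bundle $\Sym^2P\otimes\sO(2)$ outside the coordinate points. By Bertini's theorem, a general one vanishes transversally there.
\end{proof}

Let $(\ell,B)$ be admissible and let $Q\subset\P^4$ be the smooth quadric defined by $B$. We obtain a morphism
\[ f\colon C\longrightarrow F(Q)\cong\P^3,\qquad x\longmapsto \P(W_x). \]
The spaces $W_x$ form a bundle isomorphic to $\sO_C(-1)^{\oplus2}$, so that $f^*\sO_{\P^3}(2)\cong\sO_C(2)\cong K_C^2$. Therefore
\[ \tau=f^*\sO_{\P^3}(1)\otimes K_C^{-1} \]
satisfies $\tau^2\cong\sO_C$. In a family of admissible pairs, the varieties $F(Q)$ form a $\P^3$-bundle in the \'etale topology, so this line bundle exists \'etale locally on the base.

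The isomorphism class of $(C,\tau)$ is unchanged by the following operations:
\begin{enumerate}
\item[(a)] applying an element of $\mathrm{GL}(P)$ to all $\ell_i$, or multiplying $B$ by a nonzero scalar;
\item[(b)] permuting the indices $1,\dots,5$;
\item[(c)] replacing $\ell_i$ by $a_i\ell_i$ and $b_{ij}$ by $b_{ij}/(a_ia_j)$, where $a_i\in\C^*$;
\item[(d)] replacing $b_{ij}$ by $t_it_jb_{ij}$, where $t_i\in\C^*$.
\end{enumerate}
Indeed, (a) changes neither $C$ nor $Q$ nor $f$, and each of the other operations transforms $C$ and $Q$ by projective equivalences compatible with $f$. Note that (a) and (c) leave $C\subset\P^4$ unchanged, while (d) is the substitution $x_i\mapsto t_ix_i$.

For computations, we use (c) and a suitable basis of $P$ to arrange $\ell_i=(1,\lambda_i)$ with distinct $\lambda_i\in\C$. Then $C$ is cut out by
\[ q_0=\sum_{i,j}b_{ij}x_ix_j,\qquad q_1=\sum_{i,j}\frac{\lambda_i+\lambda_j}{2}\,b_{ij}x_ix_j,\qquad q_2=\sum_{i,j}\lambda_i\lambda_j\,b_{ij}x_ix_j. \]
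We set $V=H^0(C,K_C)=\langle x_1,\dots,x_5\rangle$ and consider the subspaces
\[ N=\langle q_0,q_1,q_2\rangle,\qquad D=\langle x_ix_j\mid i<j\rangle \]
of $\Sym^2V$. Since $C$ is a complete intersection, $H^0(C,K_C^2)=\Sym^2V/N$. The coefficient of $x_i^2$ in $q_k$ is $b_{ii}\lambda_i^k$, so the Vandermonde determinant shows that
\begin{equation}\label{eq:ND}
N\cap D=0.
\end{equation}

\subsection{Recovering the parameters}

For any Prym curve $(C,\tau)$, let $\Pi(C,\tau)$ be the space of linear forms on $H^0(C,K_C^2)$ that vanish on the image of the multiplication map
\[ \Sym^2H^0(C,K_C\otimes\tau)\longrightarrow H^0(C,K_C^2). \]
This is the kernel of the differential of the Prym map \cite{Bea}, although we will only use the definition. Each $\phi\in\Pi(C,\tau)$ gives a symmetric bilinear form $(v,w)\mapsto\phi(vw)$ on $H^0(C,K_C)$.

\begin{lemma}\label{lemma:pencil}
Let $(\ell,B)$ be admissible, with $\ell_i=(1,\lambda_i)$. Then $\tau$ is nontrivial, and $\Pi(C,\tau)$ consists of the forms $\phi_{u,v}$, for $(u,v)\in\C^2$, given by
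\begin{equation}\label{eq:pencil}
\phi_{u,v}(x_ix_j)=0\quad(i\neq j),\qquad \phi_{u,v}(x_i^2)=\frac{u+v\lambda_i}{b_{ii}\prod_{j\neq i}(\lambda_i-\lambda_j)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $A\subseteq H^0(C,K_C\otimes\tau)$ be the image of $H^0(\P^3,\sO(1))$ under $f^*$. The Pl\"ucker coordinates span $H^0(\P^3,\sO(2))$, and the Pl\"ucker coordinates of $W_x$ are $(\lambda_j-\lambda_i)x_ix_j$. Hence the products of elements of $A$ span the image of $D$ in $H^0(C,K_C^2)$. By \eqref{eq:ND}, this image has dimension $10$, which forces $\dim A=4$.

A linear form $\phi$ on $\Sym^2V$ vanishes on $D\oplus N$ if and only if $\phi(x_ix_j)=0$ for $i\neq j$ and
\[ \sum_{i=1}^5 b_{ii}\lambda_i^k\,\phi(x_i^2)=0\qquad\text{for }k=0,1,2. \]
The space of solutions has dimension two. By Lagrange interpolation, $\sum_i h(\lambda_i)/\prod_{j\neq i}(\lambda_i-\lambda_j)=0$ for every polynomial $h$ of degree at most three. Thus the solutions are exactly the forms \eqref{eq:pencil}.

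If $\tau$ were trivial, then $A$ would be a four-dimensional subspace of $V$ that is isotropic for all $\phi_{u,v}$. This is impossible, since $\phi_{1,0}$ is nondegenerate and $\dim V=5$. So $\tau$ is nontrivial, and \eqref{eq:rr} gives $A=H^0(C,K_C\otimes\tau)$. The description of $\Pi(C,\tau)$ follows.
\end{proof}

\begin{proposition}\label{prop:recoverfive}
Two admissible pairs define isomorphic Prym curves if and only if they are related by the operations \textup{(a)--(d)}.
\end{proposition}
\begin{proof}
Suppose that $(\ell,B)$ and $(\ell',B')$ define isomorphic Prym curves. The isomorphism is induced by a linear automorphism of $\P^4$, because both curves are canonically embedded, and it identifies the pencils $\Pi(C,\tau)$ and $\Pi(C',\tau')$.

By \eqref{eq:pencil}, the pencil $\P(\Pi(C,\tau))$ has exactly five degenerate members. The $i$-th one has kernel $\langle x_i\rangle$ and lies at $(u:v)=(-\lambda_i:1)$. In particular, these five ordered points are projectively equivalent to $([\ell_1],\dots,[\ell_5])$. The same holds for $(C',\tau')$. After applying (b), the linear automorphism of $\P^4$ is therefore diagonal, and the ordered tuples $([\ell_i])$ and $([\ell_i'])$ are projectively equivalent. Using (a), (c) and (d), we may now assume that $\ell_i=\ell'_i=(1,\lambda_i)$ and that $C=C'$ in $\P^4$.

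It remains to show that $B'$ is a multiple of $B$. Set $r_i=b'_{ii}/b_{ii}$. The quadrics $q'_0$ and $q'_2$ lie in $N$. Comparing the coefficients of $x_i^2$, we find polynomials $h_0,h_2$ of degree at most two such that
\[ r_i=h_0(\lambda_i),\qquad r_i\lambda_i^2=h_2(\lambda_i)\qquad\text{for }i=1,\dots,5. \]
The polynomial $\lambda^2h_0(\lambda)-h_2(\lambda)$ has degree at most four and five roots, so it vanishes. Hence $h_0$ is a constant $r$. Now $q'_0-rq_0$ lies in $N\cap D$, and \eqref{eq:ND} gives $B'=rB$.
\end{proof}

\subsection{The quotient}

Operation (c) disappears if we replace $(\ell,B)$ by the quantities
\[ z_i=\langle\ell_i\rangle\in\P(P),\qquad \omega_{ij}=b_{ij}\,\ell_i\wedge\ell_j\in\textstyle\bigwedge^2P,\qquad \delta_i=b_{ii}\,\ell_i^2\in\Sym^2z_i. \]
For fixed $\ell$, the map $B\mapsto(\omega,\delta)$ is a linear bijection from the symmetric matrices onto the pairs consisting of a skew-symmetric $5\times5$ matrix with entries in $\bigwedge^2P$ and an element of $\bigoplus_i\Sym^2z_i$. Two pairs $(\ell,B)$ give the same triple $(z,\omega,\delta)$ exactly when they differ by (c).

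To remove operation (d), we prescribe the kernel of $\omega$, in the manner of Bogomolov and Katsylo \cite{BK}. Let $Z\subset\P(P)^5$ be the set of ordered tuples of distinct points, and let $\sE$ be the vector bundle on $Z$ with fibers
\[ \sE_z=\Bigl\{(\omega,\delta)\Bigm| \sum_{j}\omega_{ij}=0\text{ for all }i\Bigr\}\otimes\bigl(\textstyle\bigwedge^2P\bigr)^*. \]
The condition says that $\omega$ comes from a skew-symmetric form on $\C^5/\langle(1,\dots,1)\rangle$, so $\sE$ has rank $6+5=11$. The group $\mathrm{GL}(P)\times\fS_5$ acts on $\sE$, and the twist by $(\bigwedge^2P)^*$ makes the scalars act trivially. Thus $\sE$ is linearized for $\mathrm{PGL}(P)\times\fS_5$.

\begin{corollary}\label{cor:five}
For $g=5$, Statements $(*)$ and $(**)$ of Lemma~\ref{lemma:twostatements} hold with $X=\P(\sE)$ and $G=\mathrm{PGL}(P)\times\fS_5$.
\end{corollary}
\begin{proof}
Let $U\subseteq\P(\sE)$ be the $G$-stable open subset where $(\ell,B)$ is admissible and $\omega$ has rank four. To see that it is nonempty, fix $\ell$ and take a general symmetric matrix $B$. The pair is admissible by Lemma~\ref{lemma:smoothfive}. Moreover, $\omega$ is a general skew-symmetric matrix, so its kernel is spanned by a vector $t\in(\C^*)^5$. Operation (d) replaces $\omega_{ij}$ by $t_it_j\omega_{ij}$ and produces a point of $U$.

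By Lemma~\ref{lemma:pencil}, the construction gives a morphism $m\colon U\to\sR_5$, which is constant on $G$-orbits. Suppose that two points of $U$ have the same image. By Proposition~\ref{prop:recoverfive}, after acting by $G$ and rescaling the representatives, they differ by operation (d) for some $t\in(\C^*)^5$. Both $(\omega_{ij})$ and $(t_it_j\omega_{ij})$ annihilate $(1,\dots,1)$, so $t$ lies in the kernel of $\omega$. Since $\omega$ has rank four, all $t_i$ are equal and the two points of $\P(\sE)$ coincide. This proves $(*)$.

Five general points on $\P^1$ are not permuted by any nontrivial automorphism of $\P^1$, so $G$ acts generically freely on $Z$. The quotient $Z/G$ is the moduli space of binary quintics. Its function field is $\C(I_8/I_4^2,\,I_{12}/I_4^3)$, where $I_4,I_8,I_{12}$ are the classical invariants of degrees $4$, $8$ and $12$, see \cite{GY}. By Lemma~\ref{lemma:noname}, the quotient $X/G$ is birational to $\A^2\times\P^{10}$, which proves $(**)$.
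\end{proof}

\section{Genus six and Lagrangian degeneracy loci}\label{sec:six}

\subsection{The quintic del Pezzo surface}

Let $S=\overline{\sM}_{0,5}$ be the quintic del Pezzo surface; we refer to \cite[Section~8.5]{DolCAG} for its geometry. It contains ten lines $D_{jk}$, indexed by the pairs in $\{1,\dots,5\}$. Forgetting the $i$-th point defines a conic bundle $S\to\P^1$, whose fiber class we denote by $f_i$. The pencil $|f_i|$ has three singular members $D_{jk}+D_{lm}$, one for each partition $jk|lm$ of the four indices different from $i$ into two pairs. The group $\operatorname{Aut}(S)=\fS_5$ acts on all of these by permuting the indices. We have
\[ f_i^2=0,\qquad f_i\cdot f_j=1\quad(i\neq j),\qquad f_1+\dots+f_5=-2K_S. \]
Since a general member of $|f_i|$ is a smooth rational curve and $(f_i-f_j)\cdot f_i<0$ for $i\neq j$, we also have
\begin{equation}\label{eq:vanishing}
H^0(S,\sO(-f_i))=H^1(S,\sO(-f_i))=0,\qquad H^0(S,\sO(f_i-f_j))=0\quad(i\neq j).
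\end{equation}

The linear system $|{-2K_S}|$ has dimension $15$. A smooth member $C$ is a connected curve of genus six with $K_C\cong\sO_C(-K_S)$. We use the following result on these curves.

\begin{theorem}[see \cite{SB}]\label{thm:SB}
The natural map $|{-2K_S}|/\fS_5\dashrightarrow\sM_6$ is birational.
\end{theorem}

A general curve of genus six has no nontrivial automorphisms. Hence there is a dense $\fS_5$-stable open subset $\Omega\subset|{-2K_S}|$ of smooth curves such that every isomorphism between two members of $\Omega$ is the restriction of an automorphism of $S$.

\subsection{Prym curves from Lagrangian subspaces}

Set $P_i=H^0(S,\sO(f_i))$. We fix a symplectic form on each of these two-dimensional spaces and form the orthogonal sum
\[ E=P_1\oplus\dots\oplus P_5, \]
with symplectic form $\langle\,,\rangle$. For $I\subseteq\{1,\dots,5\}$, we write $E_I=\bigoplus_{i\in I}P_i$. The Grassmannian $\LG$ of Lagrangian subspaces of $E$ is irreducible of dimension $15$ and homogeneous under $\mathrm{Sp}(E)$.

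For $s\in S$, the sections in $P_i$ that vanish at $s$ form a line. The sum of these five lines is a Lagrangian subspace $\sL_s\subset E$. As $s$ varies, we get a morphism $\gamma\colon S\to\LG$ and a subbundle
\[ \sL\cong\sO(-f_1)\oplus\dots\oplus\sO(-f_5)\subset E\otimes\sO_S. \]
Given $\Lambda\in\LG$, let $C_\Lambda\subseteq S$ be the zero scheme of the determinant of $\sL\to(E/\Lambda)\otimes\sO_S$, and let $F_\Lambda$ be the cokernel of this map. As a set,
\[ C_\Lambda=\{s\in S\mid \sL_s\cap\Lambda\neq0\}. \]
In symplectic bases of the $P_i$, a general $\Lambda$ is the graph of a symmetric matrix and a general $\sL_s$ is the graph of a diagonal matrix. This gives the equation in the introduction. It is a familiar principle that such degeneracy loci carry natural double covers, see \cite{DK} for a general treatment. We prove the case that we need.

\begin{lemma}\label{lemma:prymsix}
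For general $\Lambda\in\LG$, the scheme $C=C_\Lambda$ is a smooth member of $|{-2K_S}|$, the sheaf $F_\Lambda$ is a line bundle on $C$, and $\tau_\Lambda=F_\Lambda\otimes K_C^{-1}$ has order two. Moreover, $H^0(C,F_\Lambda)=E/\Lambda$.
\end{lemma}
\begin{proof}
Consider the subsets
\[ \Sigma_1=\{M\in\LG\mid\dim M\cap\Lambda=1\},\qquad \Sigma_2=\{M\in\LG\mid\dim M\cap\Lambda\geq2\}. \]
Given a point of $\LG$, choose a Lagrangian subspace complementary both to it and to $\Lambda$. This identifies a neighborhood of the point with the space of symmetric bilinear forms on $\Lambda$, in such a way that $M\cap\Lambda$ is the kernel of the form corresponding to $M$. Hence $\Sigma_2$ has codimension three, while $\Sigma_1$ is smooth of codimension one, with the determinant as a reduced local equation. Under the identification $T_M\LG=\Sym^2M^*$, the tangent space to $\Sigma_1$ at $M$ consists of the quadratic forms that vanish on $M\cap\Lambda$. Thus the normal bundle of $\Sigma_1$ is the square of the line bundle with fibers $(M\cap\Lambda)^*$.

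Varying $\Lambda$ translates $\Sigma_1$ and $\Sigma_2$ by $\mathrm{Sp}(E)$. By Kleiman's transversality theorem \cite{Kle}, for general $\Lambda$ the morphism $\gamma$ avoids $\Sigma_2$ and is transverse to $\Sigma_1$. Then $C$ is a smooth curve of class $f_1+\dots+f_5=-2K_S$, and we have an exact sequence
\begin{equation}\label{eq:resolution}
0\longrightarrow\sL\longrightarrow(E/\Lambda)\otimes\sO_S\longrightarrow F_\Lambda\longrightarrow0.
\end{equation}
The first map has corank one along $C$, so $F_\Lambda$ is a line bundle on $C$. The symplectic form identifies it with the line bundle with fibers
\[ E/(\sL_s+\Lambda)\cong(\sL_s\cap\Lambda)^*. \]
By transversality, its square is the normal bundle of $C$ in $S$, that is,
\[ F_\Lambda^2\cong\sO_C(C)\cong\sO_C(-2K_S)\cong K_C^2. \]
Finally, \eqref{eq:vanishing} and \eqref{eq:resolution} give $H^0(C,F_\Lambda)=E/\Lambda$. This space has dimension five, so $\tau_\Lambda$ is nontrivial by \eqref{eq:rr}.
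\end{proof}

We say that $\Lambda$ is \emph{spread} if $\Lambda\cap E_I=0$ for every set $I$ with two elements. This is an open condition on $\LG$, and Example~\ref{example:pentagon} below shows that it is nonempty. Let $U'\subset\LG$ be the dense open set of spread subspaces for which $\gamma$ avoids $\Sigma_2$ and is transverse to $\Sigma_1$. The construction works in families and defines a morphism
\[ m\colon U'\longrightarrow\sR_6,\qquad\Lambda\longmapsto(C_\Lambda,\tau_\Lambda). \]
We first compare the Prym curves as they sit inside $S$. The torus $(\C^*)^5$ acts on $E$ by scaling the summands, and its subgroup $T=\{\pm1\}^5$ preserves the symplectic form.

\begin{proposition}\label{prop:recoversix}
Let $\Lambda,\Lambda'\in U'$. The sheaves $F_\Lambda$ and $F_{\Lambda'}$ on $S$ are isomorphic if and only if $\Lambda'=\varepsilon\Lambda$ for some $\varepsilon\in T$.
\end{proposition}
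\begin{proof}
An element of $T$ preserves $\sL$, so the condition is sufficient. Conversely, an isomorphism $F_\Lambda\to F_{\Lambda'}$ induces an isomorphism $h\colon E/\Lambda\to E/\Lambda'$ on global sections. By \eqref{eq:resolution}, it also induces an automorphism of $\sL$, the kernel of both evaluation maps. By \eqref{eq:vanishing}, this automorphism is given by some $t\in(\C^*)^5$. Writing $\pr$ and $\pr'$ for the projections of $E$ onto $E/\Lambda$ and $E/\Lambda'$, we have
\[ h\circ\pr=\pr'\circ\, t \]
on every subspace $\sL_s$. These subspaces span $E$, so the equality holds on $E$. Taking kernels gives $\Lambda'=t\Lambda$.

Since $\Lambda'$ is Lagrangian, $\langle t^2v,w\rangle=\langle tv,tw\rangle=0$ for all $v,w\in\Lambda$. Hence $t^2$ preserves $\Lambda=\Lambda^\perp$. Suppose that the numbers $t_i^2$ are not all equal. Then one of their values is taken on a set $I$ of one or two indices. Let $J$ be the complement of $I$. Decomposing $\Lambda$ into eigenspaces of $t^2$ gives
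\[ \Lambda=(\Lambda\cap E_I)\oplus(\Lambda\cap E_J). \]
The first summand is zero because $\Lambda$ is spread. The second is isotropic in $E_J$, so it has dimension at most $|J|\leq4$. This is a contradiction. Thus $t$ is a scalar multiple of an element of $T$.
\end{proof}

To account for the automorphisms of $S$, note that $\sigma\in\fS_5$ induces isomorphisms
\[ \sigma_*\colon\P(P_i)=|f_i|\longrightarrow|f_{\sigma(i)}|=\P(P_{\sigma(i)}). \]
Each of them has exactly two lifts to a symplectic isomorphism $P_i\to P_{\sigma(i)}$, which differ by a sign. The direct sums of such lifts, for all $\sigma$, form a finite subgroup $G\subset\mathrm{Sp}(E)$ with an exact sequence
\begin{equation}\label{eq:group}
1\longrightarrow T\longrightarrow G\longrightarrow\fS_5\longrightarrow1.
\end{equation}
If $\tilde\sigma\in G$ lies over $\sigma$, then $\tilde\sigma\sL_s=\sL_{\sigma(s)}$ for all $s\in S$. It follows that $G$ preserves $U'$ and that
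\begin{equation}\label{eq:equivariance}
C_{\tilde\sigma\Lambda}=\sigma(C_\Lambda),\qquad F_{\tilde\sigma\Lambda}\cong\sigma_*F_\Lambda.
\end{equation}

\begin{corollary}\label{cor:sixfibers}
For $g=6$, Statement $(*)$ of Lemma~\ref{lemma:twostatements} holds with $X=\LG$ and the group $G$ of \eqref{eq:group}.
\end{corollary}
\begin{proof}
A smooth curve has finitely many line bundles of order two. By Proposition~\ref{prop:recoversix}, the morphism $U'\to|{-2K_S}|$, $\Lambda\mapsto C_\Lambda$, therefore has finite fibers. Both spaces have dimension $15$, so it is dominant. Hence the preimage $U$ of $\Omega$ is a dense $G$-stable open subset of $\LG$.

By \eqref{eq:equivariance}, the map $m$ is constant on $G$-orbits. Conversely, let $\Lambda,\Lambda'\in U$ define isomorphic Prym curves. By the choice of $\Omega$, the isomorphism is the restriction of some $\sigma\in\fS_5$, so that $F_{\Lambda'}\cong\sigma_*F_\Lambda\cong F_{\tilde\sigma\Lambda}$ for a lift $\tilde\sigma\in G$. Proposition~\ref{prop:recoversix} shows that $\Lambda'\in T\tilde\sigma\Lambda$.
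\end{proof}

\section{Fifteen points on five lines}\label{sec:fifteen}

What remains is Statement $(**)$ in genus six. We divide $\LG$ first by $T$ and then by $\fS_5$.

Let $\Lambda$ be spread, let $I$ be a set of three indices and let $J$ be its complement. The space $\Lambda+E_J$ has dimension nine, so its orthogonal complement $\Lambda\cap E_I$ is a line. Let $v^I$ be a generator. Its components $v^I_i\in P_i$, for $i\in I$, are all nonzero because $\Lambda$ is spread. If $\{i,j,k,l,m\}=\{1,\dots,5\}$, then
\[ 0=\langle v^{ijk},v^{ilm}\rangle=\langle v_i^{ijk},v_i^{ilm}\rangle. \]
Hence $v_i^{ijk}$ and $v_i^{ilm}$ define the same point of $\P(P_i)$. We denote it by $p_\alpha(\Lambda)$, where $\alpha$ stands for the symbol $(i;jk|lm)$. There are fifteen such symbols, three for each index $i=i(\alpha)$. On the open set of spread subspaces, we obtain a morphism
\[ \Phi\colon\Lambda\longmapsto(p_\alpha(\Lambda))_\alpha\ \in\ Y=\prod_\alpha\P(P_{i(\alpha)})\cong(\P^1)^{15}. \]
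It is equivariant for the group $H=\mathrm{SL}(P_1)\times\dots\times\mathrm{SL}(P_5)\subset\mathrm{Sp}(E)$, whose center $T$ acts trivially on $Y$. It is also equivariant for $G$, which acts on $Y$ through $\fS_5$ by the rule
\[ (\sigma y)_{\sigma\alpha}=\sigma_*(y_\alpha). \]
Let $Y^\circ\subset Y$ be the open set where the three points on each line $\P(P_i)$ are distinct. We need one subspace that maps to $Y^\circ$. It is given by the adjacency matrix of a pentagon, a construction familiar from the five-qubit code in quantum information theory \cite{SW}.

\begin{example}\label{example:pentagon}
We read the indices modulo $5$ and choose bases $a_i,b_i$ of $P_i$ with $\langle a_i,b_i\rangle=1$. Let $\Lambda_0$ be the span of the five vectors
\[ w_i=a_i+b_{i-1}+b_{i+1}. \]
This is the graph of a symmetric matrix, so it is Lagrangian. The component of $w=\sum c_iw_i$ in $P_j$ is
\[ c_ja_j+(c_{j-1}+c_{j+1})b_j. \]
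Suppose that three components of $w$ vanish. Up to rotation, their indices are $\{-1,0,1\}$ or $\{-2,0,2\}$. In the first case $c_{-1}=c_0=c_1=0$, and the components at $\pm1$ give $c_{\pm2}=0$. In the second case $c_{-2}=c_0=c_2=0$, and the components at $\pm2$ give $c_{\pm1}=0$. Hence $\Lambda_0$ is spread.

The vectors $w_0$, $w_1$ and $w_0-w_2+w_4$ lie in $E_I$ for $I=\{0,1,4\}$, $\{0,1,2\}$ and $\{0,2,4\}$, respectively. These sets represent the three partitions $14|23$, $12|34$ and $24|13$. The components of the three vectors in $P_0$ are
\[ a_0,\qquad b_0,\qquad a_0+b_0, \]
which define distinct points of $\P(P_0)$. By rotational symmetry, $\Phi(\Lambda_0)\in Y^\circ$.\hfill$\Diamond$
\end{example}

\begin{proposition}\label{prop:fifteen}
The map $\Phi$ induces an $\fS_5$-equivariant birational map $\LG/T\dashrightarrow Y$.
\end{proposition}
\begin{proof}
The group $H/T=\prod_i\mathrm{PGL}(P_i)$ acts simply transitively on $Y^\circ$. Since $\Phi(\Lambda_0)\in Y^\circ$, the stabilizer of $\Lambda_0$ in $H$ is contained in $T$. The orbit $H\Lambda_0$ thus has dimension $15$, so it is open and dense in $\LG$. It is mapped onto $Y^\circ$, and $\Phi(h\Lambda_0)=\Phi(h'\Lambda_0)$ holds if and only if $h'\in Th$. Therefore $\Phi$ induces a bijective morphism $(H\Lambda_0)/T\to Y^\circ$, which is birational.
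\end{proof}

\begin{lemma}\label{lemma:linear}
The quotient $Y/\fS_5$ is rational. In particular, for $g=6$, Statement $(**)$ of Lemma~\ref{lemma:twostatements} holds with $X=\LG$ and the group $G$ of \eqref{eq:group}.
\end{lemma}
\begin{proof}
Consider the symbol $\alpha_0=(5;12|34)$. Let $\xi_{\alpha_0}$ be the coordinate on the pencil $\P(P_5)=|f_5|$ that takes the values $\infty$, $1$ and $-1$ at the singular members
\[ D_{12}+D_{34},\qquad D_{13}+D_{24},\qquad D_{14}+D_{23}. \]
The stabilizer of $\alpha_0$ in $\fS_5$ is a dihedral group of order eight. Its even elements form the Klein four-group and fix all three singular members, so they fix $\xi_{\alpha_0}$. Its odd elements fix the first member and exchange the other two, so they change the sign of $\xi_{\alpha_0}$. Since $\fS_5$ is transitive on the symbols, the formula
\[ \xi_{\sigma\alpha_0}=\sgn(\sigma)\cdot\xi_{\alpha_0}\circ\sigma_*^{-1} \]
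gives a well-defined coordinate on each factor of $Y$. These coordinates satisfy $\xi_{\sigma\alpha}(\sigma_*p)=\sgn(\sigma)\,\xi_\alpha(p)$. Hence they identify a dense open subset of $Y$ with the linear representation
\[ R=\sgn\otimes\,\C^{15} \]
of $\fS_5$, where $\C^{15}$ is the permutation representation on the symbols.

The vectors whose coordinates $\xi_\alpha$ depend only on $i(\alpha)$ form a subrepresentation $R'\cong\sgn\otimes\,\C^5$. Let $R''$ be an invariant complement. Then $R$ is equivariantly birational to the total space of the vector bundle $\sO(-1)\oplus(R''\otimes\sO)$ of rank $11$ on $\P(R')$. The group $\fS_5$ acts on $\P(R')=\P^4$ by permuting the coordinates. This action is generically free, and the quotient has function field $\C(e_2/e_1^2,\dots,e_5/e_1^5)$, where the $e_k$ are the elementary symmetric polynomials. By Lemma~\ref{lemma:noname}, the quotient $Y/\fS_5$ is birational to $\A^4\times\A^{11}$. By Proposition~\ref{prop:fifteen}, so is $\LG/G$.
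\end{proof}

We can now put the two genera together.

\begin{theorem}\label{theorem:main}
The moduli spaces $\sR_5$ and $\sR_6$ of Prym curves of genus five and six are rational. More precisely, they are birational over $\Q$ to $\P^{12}$ and $\P^{15}$, respectively.
\end{theorem}
\begin{proof}
The hypotheses of Lemma~\ref{lemma:twostatements} hold for $g=5$ by Corollary~\ref{cor:five}, and for $g=6$ by Corollary~\ref{cor:sixfibers} and Lemma~\ref{lemma:linear}. Hence both spaces are rational over $\C$, and together with Proposition~\ref{prop:fifteen} we obtain birational maps
\begin{equation}\label{eq:final}
\P(\sE)/(\mathrm{PGL}(P)\times\fS_5)\dashrightarrow\sR_5,\qquad Y/\fS_5\dashrightarrow\sR_6.
\end{equation}

The space $\sR_g$ is defined over $\Q$, and a field automorphism of $\C$ acts on its complex points by conjugating the Prym curves. The bundle $\sE$ with its group action is defined over $\Q$. So are the surface $S$, its automorphisms, its lines and its five pencils, and we may choose the symplectic forms on the $P_i$ over $\Q$. Conjugating $(\ell,B)$ or $\Lambda$ conjugates the associated Prym curve, and $\Phi$ commutes with conjugation as well. Thus the graphs of the maps \eqref{eq:final} are stable under all field automorphisms of $\C$, which means that these maps are defined over $\Q$.

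Finally, both quotients in \eqref{eq:final} are rational over $\Q$. Indeed, the invariants $I_4,I_8,I_{12}$, the coordinates $\xi_\alpha$ and the decomposition $R=R'\oplus R''$ can all be taken with rational coefficients, and Lemma~\ref{lemma:noname} holds over $\Q$.
\end{proof}

\end{document}
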